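\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PW}{P^{\mathbb W}}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\bz}{\bar\zeta}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1: #2.}}

\title{Directed Polymers at Weak Disorder:\\ the Exact Rate of Convergence to Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Comets and Yoshida proved that, in transverse dimension $d\ge3$, the directed polymer at weak disorder converges in probability to Brownian motion. We find the exponent of the rate of convergence, for almost every environment and in the whole weak disorder region. Let $p^*$ be the critical moment exponent of the partition function and $\kappa=d(p^*-1)$. The Prokhorov distance from the law of the rescaled path to the Wiener measure is $n^{-\alpha+o(1)}$, where $\alpha=\min\{\frac{\kappa-2}{2\kappa+2},\frac{d-2}4\}$. We also prove a strong invariance principle with the optimal error exponent, which is $1/\kappa$ for $d\ge4$ and $\max\{1/\kappa,1/6\}$ for $d=3$.
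\end{abstract}

\section{Introduction}

A directed polymer is a random walk reweighted by a random potential in space and time. Let $P$ be the law of the simple random walk $\om$ on $\Z^d$, started at $0$ and linearly interpolated. The environment $\eta=\{\eta(t,x);\,t\ge1,\,x\in\Z^d\}$ is a family of non-constant i.i.d.\ variables with law $Q$. Expectations are written $P[\cdot]$ and $Q[\cdot]$, and we assume that $\lambda(\beta)=\ln Q[e^{\beta\eta(1,0)}]$ is finite for all real $\beta$. For $\beta>0$ put
$$
\zeta(t,x)=e^{\beta\eta(t,x)-\lambda(\beta)},\qquad \bz_n=\prod_{t=1}^n\zeta(t,\om_t),\qquad W_n=P[\bz_n],\qquad Z_n(x)=P[\bz_n;\om_n=x].
$$
The {\bf polymer measure} is $\mu_n=W_n^{-1}\bz_nP$. The martingale $W_n$ has a limit $W_\infty$, and {\bf weak disorder} means that $W_\infty>0$ a.s. For $d\ge3$ this holds below a critical value $\beta_c\in(0,\infty]$ \cite{CY}, and also at $\beta_c$ when it is finite (see \cite{JL1,JL3} and the references there).

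Let $\PW$ be the law of the Brownian motion $B$ with covariance $d^{-1}I_d$, and let $\om^{(n)}=(\om_{nt}/\sqrt n)_{0\le t\le1}$. Diffusive behavior was first proved when $W_n$ is bounded in $L^2$ \cite{IS,Bol,AZ,SZ}. Comets and Yoshida removed this restriction.

\medskip\noindent{\bf Theorem A} \cite{CY}. {\it Assume $d\ge3$ and weak disorder. For every bounded continuous function $F$ on $C([0,1],\R^d)$, $\mu_n[F(\om^{(n)})]\to\PW[F]$ in $Q$-probability. Moreover, $W_n\to W_\infty$ in $L^1$, the measures $\mu_n$ converge weakly a.s.\ to a measure $\mu$, and $Q\mu\ll P$.}
\medskip

Lacoin \cite{Lac} gave a short proof of the invariance principle. Junk \cite{J1} proved an almost sure central limit theorem for a Brownian version of the model in the interior of the weak disorder phase. Local limit theorems beyond the $L^2$ region are due to Junk \cite{J2} and to Junk and Lacoin \cite{JL3}, who also treat the polymer with a fixed endpoint. At small $\beta$, rates are known for the corrections to the law of the endpoint \cite{BMP}, for its averaged law in a continuous model \cite{GH}, and for the convergence of $W_n$ \cite{CL}. We know of no earlier rate for the law of the whole path, even at small $\beta$.

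The rate turns out to be governed by
$$
p^*=\sup\Big\{p\ge1:\ \sup_nQ[W_n^p]<\infty\Big\}.
$$
We use two results of Junk and Lacoin on this exponent.

\medskip\noindent{\bf Theorem B.} {\it Assume $d\ge3$, $\beta>0$ and weak disorder.

{\rm (i) \cite[Theorem 2.1 and its corollaries]{JL2}} One has $1+\frac2d\le p^*<\infty$, and there is $c>0$ such that $Q(\sup_{t,x}Z_t(x)>u)\ge cu^{-p^*}$ for all large $u$.

{\rm (ii) \cite[Theorem 1 and its corollary]{JL3}} For $1\le p<p^*$ there is $C$ such that, for all $t\ge1$ and all $x$,}
\begin{equation}\label{p2p}
Q[Z_t(x)^p]^{1/p}\le Ct^{-d/2}e^{-|x|^2/(Ct)}.
\end{equation}

Write $\mu_\infty=\mu$. For $k\le\infty$, let $\Pi_n(\mu_k)$ be the Prokhorov distance, for the uniform norm on $[0,1]$, between $\PW$ and the law of $\om^{(n)}$ under $\mu_k$. Set
$$
\kappa=d(p^*-1)\in[2,\infty).
$$
Our main result is the following.

\begin{theorem}\label{th1}
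Assume $d\ge3$, $\beta>0$ and weak disorder. Then, $Q$-a.s.,
$$
\lim_{n\to\infty}\frac{\ln\Pi_n(\mu_n)}{\ln n}=\lim_{n\to\infty}\frac{\ln\Pi_n(\mu)}{\ln n}=-\alpha,
\qquad\text{where}\quad \alpha=\min\Big\{\frac{\kappa-2}{2\kappa+2},\ \frac{d-2}4\Big\}.
$$
\end{theorem}

Next we determine how close the unscaled path can be kept to a Brownian path. For a fixed environment, let
$$
D_n(\mu_k,r)=\min\ \mathrm{Prob}\Big(\max_{t\le n}|\om_t-B_t|>r\Big),
$$
where the minimum is over all couplings of $\mu_k$ and $\PW$.

\begin{theorem}\label{th2}
Under the same assumptions, let $\gamma_*=1/\kappa$ if $d\ge4$, and $\gamma_*=\max\{1/\kappa,1/6\}$ if $d=3$. The following holds for $Q$-a.e.\ environment.

{\rm (a)} If $\gamma>\gamma_*$, then $D_n(\mu_n,n^\gamma)\to0$, and there is a coupling of $\mu$ and $\PW$ under which $|\om_t-B_t|=O(t^\gamma)$ a.s.

{\rm (b)} If $\gamma<\gamma_*$, then $D_n(\mu_n,n^\gamma)\to1$, and $\limsup_{t\to\infty}t^{-\gamma}|\om_t-B_t|=\infty$ a.s.\ under every coupling of $\mu$ and $\PW$.
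\end{theorem}

\begin{remark}
When $\beta_c<\infty$, the map $\beta\mapsto\kappa$ is a decreasing bijection from $(0,\beta_c]$ onto $[2,\infty)$ \cite[Proposition 1.1]{JL4}. The convergence in Theorem A is therefore almost sure and polynomially fast for $\beta<\beta_c$, and slower than any power at $\beta_c$. We identify exponents only. In particular, at $\beta_c$ we give no upper bound on $\Pi_n$ beyond Theorem A.
\end{remark}

The exponents can be read as follows. A site where the partition function is of order $r^d$ attracts the path from distance $r$, and the polymer meets such sites with frequency $r^{-\kappa}$. It thus resembles a walk whose steps have tail exponent $\kappa$. For such walks, $n^{1/\kappa}$ is the error in the strong approximation \cite{KMT}, and $n^{-(\kappa-2)/(2\kappa+2)}$ is the classical Prokhorov rate (see \cite{Bor} for $\kappa\le3$). For $d=3$, the Gaussian fluctuations of the environment create a second obstruction.

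Our coupling follows the dyadic scheme of Koml\'os, Major and Tusn\'ady \cite{KMT}. Each midpoint is revealed gradually by F\"ollmer's process \cite{Fol}, a device used for quantitative central limit theorems by Eldan, Mikulincer and Zhai \cite{EMZ}. We run this construction under the size-biased law, which Birkner \cite{Bir} introduced for polymers. The coupling error is then an integral of the shifts that the environment produces in certain conditional means. The main work is to bound these shifts with the correct tail.

Section \ref{s2} collects notation and extends \eqref{p2p} to walks with a small drift. Section \ref{s3} proves a deviation inequality, which is applied to polymer bridges in Section \ref{s4}. The coupling is built in Section \ref{s5}, and the lower bounds are proved in Section \ref{s6}.

\section{Notation and preliminary facts}\label{s2}

From now on $d\ge3$, $\beta>0$ and weak disorder holds. A site is a pair $i=(t,x)$, and $t_i$ denotes its time. We put $\xi_i=\zeta(i)-1$ and $\chi=Q[\xi_i^2]>0$, and write $\theta_{t,x}$ for the shift of the environment. The norms of $L^s(Q)$ and $\ell^s$ are $\|\cdot\|_s$ and $|\cdot|_s$.

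We write $a\ls b$ if $a\le n^{o(1)}b$ as $n\to\infty$, uniformly in all parameters that have not been declared fixed. A quantity is {\it negligible} if it is $O(n^{-A})$ for every $A$.

By Strassen's theorem \cite{Str},
\begin{equation}\label{str}
D_n(\mu_k,r)=\max_E\{\mu_k(E)-\PW(E^r)\},\qquad \Pi_n(\mu_k)=\inf\{x>0:\ D_n(\mu_k,x\sqrt n)\le x\}.
\end{equation}
Here $E$ runs over the sets of nearest neighbor paths of length $n$, and $E^r$ is the closed $r$-neighborhood of $E$.

The size-biased law with horizon $N$ is $\tQ=\bz_N\,(Q\otimes P)$. Under $\tQ$ the path has law $P$, the environment has law $W_NQ$, and the conditional law of the path given the environment is $\mu_N$.

Let $(\xi_i)$ be any sequence of centered i.i.d.\ variables, and let $(c_i)$ be a predictable sequence in a Hilbert space. The Burkholder and Rosenthal inequalities (see \cite{Pin}) give
\begin{align}
\Big\|\sum c_i\xi_i\Big\|_s&\le C_s\|\xi\|_s\,\Big\|\Big(\sum|c_i|^2\Big)^{1/2}\Big\|_s&&(s\ge2),\label{B1}\\
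\Big\|\sum c_i\xi_i\Big\|_s&\le C_s\|\xi\|_s\,\Big(\sum\|c_i\|_s^{s\wedge2}\Big)^{1/(s\wedge2)}&&(s>1).\label{B2}
\end{align}
When we apply them, sites are ordered first by time.

For $h\in\R^d$ with $|h|\le1$, the walk with tilt $h$ has kernel $q_t(x)=e^{h\cdot x}P(\om_t=x)/P[e^{h\cdot\om_t}]$ and velocity $v=h/d+O(|h|^3)$. It satisfies $q_t(x)\le Ct^{-d/2}$ and Hoeffding's inequality. We denote its partition functions by $W^h_t$ and $Z^h_t(x)$.

\begin{lemma}\label{drift}
Fix $p\in(1,p^*)$ and $\delta,K>0$. If $n^\delta\le m\le n$, $|h|\le K\sqrt{(\ln n)/m}$ and $1\le t\le m$, then
$$\|W^h_t\|_p\ls1\qquad\text{and}\qquad\|Z^h_t(x)\|_p\ls t^{-d/2}.$$
\end{lemma}

\begin{proof}
Fix $M$. If $|h|\sqrt t\le M$, then \eqref{p2p} holds for $Z^h_t$ with a constant depending on $M$. Together with Theorem A, this shows that $W^h_t\to W_\infty$ in probability as $t\to\infty$, uniformly in such $h$. The bound is also available for a larger exponent, so the convergence holds in $L^p$. Hence $\|W^h_t\|_p\le C_0:=2\|W_\infty\|_p$ when $t\ge t_0(M)$ and $|h|\sqrt t\le M$.

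The Markov property and Minkowski's inequality give
$$
\|W^h_{t+t'}\|_p\le\|W^h_t\|_p\|W^h_{t'}\|_p,\qquad \|Z^h_{t+t'}(x)\|_p\le\|W^h_t\|_p\sup_y\|Z^h_{t'}(y)\|_p.
$$
Cut $[0,m]$ into pieces of length $\lfloor M^2m/(K^2\ln n)\rfloor$. Since $\|W_t^h\|_p$ increases with $t$, we get $\|W^h_t\|_p\le C_0^{1+2K^2M^{-2}\ln n}$ for large $n$. As $M$ is arbitrary, the first claim follows. For the second, take a last piece of length $t\wedge\lfloor m/\ln n\rfloor$.
\end{proof}

\section{A deviation inequality for partition functions}\label{s3}

In this section and the next, $\kappa>2$. We fix $p\in(1+\frac2d,p^*)$ and $K>0$, and put
$$\kappa_p=d(p-1),\qquad \bar p=p\wedge2.$$
Note that $\kappa_p\ge p$ and $d(\bar p-1)>2$. We also fix a sequence $\Gamma=n^{o(1)}$ with $\Gamma\ge\ln^4n$, to be chosen in Section \ref{s4}. The parameters $m,r,h$ satisfy
$$m\le n,\qquad n^{1/\kappa_p}\le r\le\sqrt m,\qquad |h|\le K\sqrt{(\ln n)/m}.$$

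Call a probability $\nu$ on $\Z^d$ {\it spread} around a point if it is supported within distance $\Gamma r$ of that point and $\max\nu\le\Gamma r^{-d}$. Start the tilted walk from a spread law $\nu$. For $i=(t,x)$ with $1\le t\le m$, let $u_i$ be the expectation of $\one_{\om_t=x}\prod_{0<s<t}\zeta(s,\om_s)$ for this walk, and let $\bar u_i=Q[u_i]$. All sums below run over the $n^{O(1)}$ sites that the walk can reach. Write $q(t,x)=q_t(x)$ for $t\ge1$ and $q(t,x)=0$ otherwise. Then
\begin{equation}\label{she}
u_i=\bar u_i+\sum_jq(i-j)u_j\xi_j.
\end{equation}
With $w_i=(r+\sqrt{t_i})^{-d}$, we have
\begin{equation}\label{mom}
\|u_i\|_p\ls w_i,\qquad \sum_iQ[u_i^p]\ls r^{2-\kappa_p}.
\end{equation}
Indeed, Lemma \ref{drift} gives $\|u_i\|_p\ls t_i^{-d/2}$. Bounding $\nu$ by its maximum and reversing time, it also gives $\|u_i\|_p\ls r^{-d}$. The same bounds hold for a fixed $p'\in(p,p^*)$. At time $t$, $Q[u_i]$ is negligible outside a ball of radius $\Gamma^2(r+\sqrt t)$, and by interpolation so is $Q[u_i^p]$. The sum in \eqref{mom} is thus $\ls\sum_t(r+\sqrt t)^{-\kappa_p}\ls r^{2-\kappa_p}$.

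The next inequality is of Fuk--Nagaev type. Above the Gaussian scale $|f|_2$, it improves on the $p$-th moment bound.

\begin{proposition}\label{FN}
Let $\phi_i$ be deterministic vectors in a Hilbert space. Put $f_i=w_i|\phi_i|$ and $N=\sum_iu_i\xi_i\phi_i$. For fixed $\e>0$ and all $R\ge n^\e|f|_2$,
$$
Q(|N|>R)\ls R^{-p}\big(|f|_p^p+r^{2-\kappa_p}|f|_2^p\big).
$$
\end{proposition}

\begin{proof}
For $p\le2$ this follows from \eqref{B2} and \eqref{mom}. Let $p>2$.

\step1{a majorant of $|\phi|$} Since $W_n$ is bounded in $L^2$, we have $\chi\sum_iq(i)^2<1$ for $h=0$. By dominated convergence, this sum is at most some constant $\vartheta_0<1$ for large $n$. Fix $\vartheta\in(\vartheta_0,1)$, let $\tau=\ln^4n$, and set
$$
J(i)=\chi q(i)^2\big(\vartheta^{-1}\one_{t_i\le\tau}+\ln n\,\one_{t_i>\tau}\big),\qquad U=\sum_{k\ge0}J^{*k}.
$$
The mass of $J$ is at most $\vartheta_0/\vartheta+C/\ln n$, so $U$ has bounded mass. In the convolution $J^{*k}(t,x)$, one of the $k$ steps lasts at least $t/k$. Since $J(t,x)\ls t^{-d}$, this gives $U(t,x)\ls t^{-d}$ for $t\ge1$.

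Define $\Phi_j\ge|\phi_j|$ by $\Phi_j^2=\sum_iU(i-j)|\phi_i|^2$. Then
\begin{equation}\label{super}
\sum_iJ(i-j)\Phi_i^2\le\Phi_j^2.
\end{equation}
If $t_i\le2t_j+r^2$, then $w_j\le Cw_i$. Otherwise $U(i-j)\ls w_i^2$. Therefore
$$
\Phi_j^2\ls w_j^{-2}\sum_iU(i-j)f_i^2+|f|_2^2.
$$
Put $Y_i=\Phi_iu_i$ and $\bar Y_i=\Phi_i\bar u_i$. Using \eqref{mom}, the bound $\sum_j\bar u_j^2\ls1$, and Young's inequality in $\ell^1$ and $\ell^{p/2}$, we obtain
\begin{equation}\label{Ybd}
|\bar Y|_2\ls|f|_2,\qquad \sum_iQ[Y_i^p]\ls|f|_p^p+r^{2-\kappa_p}|f|_2^p.
\end{equation}

\step2{the stopped field} Let $a\ge|f|_2$. Put $\hat Y_i=Y_i$ if $Y_j\le a$ for all $j$ with $t_j\le t_i$, and $\hat Y_i=0$ otherwise. This field is predictable. We claim that $S=|\hat Y|_2$ satisfies
\begin{equation}\label{Sbd}
\|S\|_s\ls a\qquad\text{for each fixed }s\ge4.
\end{equation}
Let $c_{ij}=\Phi_iq(i-j)/\Phi_j$, with $0/0=0$. By \eqref{she}, $\hat Y_i\le|\bar Y_i+\sum_jc_{ij}\hat Y_j\xi_j|$. Split the last sum into $N'_i$, where $t_i-t_j\le\tau$, and $N''_i$, where $t_i-t_j>\tau$. Then $S\le|\bar Y|_2+|N'|_2+|N''|_2$. By \eqref{super},
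$$
\chi\sum_{i:\,t_i-t_j\le\tau}c_{ij}^2\le\vartheta,\qquad \chi\sum_{i:\,t_i-t_j>\tau}c_{ij}^2\le\frac1{\ln n}.
$$
Hence \eqref{B1} gives $\|\,|N''|_2\|_s\le C_s(\ln n)^{-1/2}\|S\|_s$.

For $N'$ we need a constant smaller than $1$. Let $G$ be the Gram matrix of the vectors $(c_{ij}\one_{t_i-t_j\le\tau})_i$. Its entries are at most $\vartheta/\chi$, and each row has $O(\tau^{d+1})$ non-zero entries. We have
$$
|N'|_2^2=\chi\sum_jG_{jj}\hat Y_j^2+\sum_jG_{jj}\hat Y_j^2(\xi_j^2-\chi)+2\sum_j\xi_j\hat Y_j\sum_{j'<j}G_{jj'}\hat Y_{j'}\xi_{j'}.
$$
The first term is at most $\vartheta S^2$. The other two are martingale transforms whose $j$-th coefficient is at most $C\tau^{d+1}a(1+\max|\xi|)\hat Y_j$. All moments of $\xi$ are finite, so $\|\max|\xi|\,\|_s\ls1$. By \eqref{B1} and Schwarz's inequality, these two terms have $L^{s/2}$ norm $\ls a\|S\|_s$. Altogether,
$$
\|S\|_s\le n^{o(1)}a+(\sqrt\vartheta+o(1))\|S\|_s+n^{o(1)}(a\|S\|_s)^{1/2}.
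$$
Since $S$ is bounded, \eqref{Sbd} follows.

\step3{conclusion} Take $a=n^{-\delta}R$ with $0<\delta\le\e$. On the event $\{\max Y\le a\}$ we have $N=\sum_i\hat Y_i\xi_i\phi_i/\Phi_i$. By \eqref{B1} and \eqref{Sbd}, this sum exceeds $R$ in norm with negligible probability. By \eqref{Ybd}, $Q(\max Y>a)$ is at most $n^{\delta p+o(1)}$ times the claimed bound. Since $\delta$ is arbitrary, this proves the proposition for $R\le n^C|f|_2$, for any fixed $C$.

For $R>n^C|f|_2$, apply \eqref{B2} with the exponent $p'$. It gives $Q(|N|>R)\ls(|f|_2/R)^{p'}$, which suffices if $C$ is large.
\end{proof}

\section{The midpoint of a polymer bridge}\label{s4}

Let $x,x'\in\Z^d$ have the same parity, let $z_*\in\R^d$, and let $0<\rho^2\le m/(2d)$. Write $P^x$ for the law of the walk started at $x$. Consider the random measure
\begin{equation}\label{M}
M(z)=P^x\Big[\prod_{0<t<2m}\zeta(t,\om_t);\ \om_m=z,\ \om_{2m}=x'\Big]\exp\Big\{-\frac{|z-z_*|^2}{2\rho^2}+\frac dm\Big|z-\frac{x+x'}2\Big|^2\Big\},
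\end{equation}
and put $V=\sum_zM(z)$ and $X=\sum_z(z-z_*)M(z)$. In Section \ref{s5}, $M/V$ will be the law of the midpoint given a noisy observation of it.

\begin{proposition}\label{mid}
Fix $\e>0$. Assume that $m\le n$, that $n^{1/\kappa_p}\le r\le n^{-\e}\rho$, and that $|z_*-x|$ and $|z_*-x'|$ are at most $\frac Kd\sqrt{m\ln n}$. If $d=3$, assume also that $r^2\ge\rho$. Then, with $R=n^\e r$,
$$
Q\big[(|X|-RV)_+\big]\ls R\,m\,r^{-\kappa_p}\,Q[V].
$$
\end{proposition}

\begin{proof}
\step1{centering} Let $h=d(z_*-x)/m$ and $h'=d(z_*-x')/m$. The corresponding velocities satisfy $x+mv=z_*+O(1)$ and $x'+mv'=z_*+O(1)$. After multiplying $M$ by a deterministic constant, we have
$$
M(z)=m^d\rho^{-d}A(z)A'(z)\psi(z-z_*),\qquad \psi(y)=\exp\Big\{-\frac{|y|^2}{2\rho^2}+\frac dm|y|^2\Big\}\le1.
$$
Here $A(z)$ is the partition function from $(0,x)$ to $(m,z)$ with tilt $h$. Likewise $A'(z)$ is that of the walk run backward from $(2m,x')$ with tilt $h'$, without the weights at times $2m$ and $m$. The fields $A$ and $A'$ are independent.

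By Hoeffding's inequality, $Q[M(z)]\le n^{O(1)}e^{-c|z-z_*|^2/\rho^2}$. At a negligible cost we may therefore set $\psi(y)=0$ for $|y|>\rho\ln n$.

Let $g(y)=2(d/2\pi m)^{d/2}e^{-d|y|^2/(2m)}$. The tilted steps have covariance $d^{-1}I_d+O(|h|^2)$. So the local limit theorem, with its usual error $O(t^{-(d+1)/2})$, gives
\begin{equation}\label{llt}
|q_t(y)-g(y-tv)|\ls m^{-(d+1)/2}\Big(1+\frac{m-t}{\sqrt m}\Big)
\end{equation}
for $m/2\le t\le m$ and $y$ of the parity of $t$. In particular $Q[V]\ge c>0$. It remains to prove that $Q[(|X|-RV)_+]\ls Rmr^{-\kappa_p}$.

\step2{spreading the endpoints} Let $T=\lceil r^2\rceil$. We split the measure $Z^h_T$ into three parts.
\begin{itemize}
\item The {\it far} part is its restriction to $\{|y-Tv|>r\ln n\}$. It has negligible expected mass.
\item The {\it good} part is its restriction to the remaining points at which $Z_T^h(y)\le\frac14\Gamma r^{-d}$, provided this restriction has mass at least $\frac14$. Otherwise the good part is zero.
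\item The {\it leftover} is the rest.
\end{itemize}
By Lemma \ref{drift}, the leftover has expected mass at most $\frac14+n^{o(1)}\Gamma^{1-p}$. We choose $\Gamma$ so that this is at most $\frac12$. Now restart the polymer from each atom of the leftover, split it in the same way after $T$ more steps, and repeat this $\lceil\ln^2n\rceil$ times.

This writes $A$, up to a term of negligible expected mass, as a positive combination of partition functions started at times $t_0\ls r^2$ from laws $\nu$ spread around $z_*-(m-t_0)v$. Each law $\nu$ and its coefficient depend only on the environment up to time $t_0$. The sum of the coefficients has mean at most $1$. We decompose $A'$ in the same way.

The functional $(|X|-RV)_+$ is subadditive and positively homogeneous in $M$. By conditioning, we may thus assume that $A$ and $A'$ start from deterministic spread laws $\nu$ and $\nu'$, and run for $m_1$ and $m_2$ steps, with $m-m_1\ls r^2$ and $m-m_2\ls r^2$. By \eqref{llt}, we still have $Q[V]\ge c$. In each half we now count time from its own starting point.

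\step3{expansion} Let $F(z)$ be either $1$ or a coordinate of $z-z_*$, and put $X_F=\sum_zF(z)M(z)$. For a site $i=(t,y)$ of the first half, with $0\le t\le m_1$, define
$$
s_i=m_1-t,\qquad q_i(z)=q_{s_i}(z-y),\qquad \ell_i=(r+\sqrt t)\wedge(\rho+\sqrt{s_i}).
$$
Let $b_i=1$ if $F=1$, and $b_i=\ell_i\wedge\rho$ otherwise. We use the index $j$ and primes for the same objects in the second half. Set
$$
\phi_{ij}=m^d\rho^{-d}\sum_zq_i(z)q'_j(z)\psi(z-z_*)F(z).
$$
An index $\nu$ or $\nu'$ denotes the average over the sites at time $0$. Expanding $A$ and $A'$ as in \eqref{she}, we get $Q[X_F]=\phi_{\nu\nu'}$ and
\begin{equation}\label{exp}
X_F-Q[X_F]=\sum_iu_i\xi_i\phi_{i\nu'}+\sum_ju'_j\xi_j\phi_{\nu j}+\sum_{i,j}u_i\xi_i\,u'_j\xi_j\,\phi_{ij}.
\end{equation}
If $|y-(z_*-s_iv)|>\Gamma^2\ell_i$, then either $Q[u_i]$ is negligible, or $q_i$ is negligible on the support of $\psi(\cdot-z_*)$. We discard such sites in both halves, at a negligible cost in $L^1$. Each time slice then contains $\ls\ell^d$ sites, where $\ell$ is the common value of $\ell_i$ on that slice.

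Let $f_{ij}=w_iw_j|\phi_{ij}|$. We claim that
\begin{equation}\label{fij}
f_{ij}\ls\begin{cases}(b_i+b_j)\,\ell_i^{-d}\ell_j^{-d}&\text{if }s_i\vee s_j\ge\rho^2,\\[2pt]
b_i\,\ell_i^{-d}\sum_zq_i(z)q'_j(z)&\text{if }s_i\vee s_j<\rho^2.\end{cases}
\end{equation}
In the second case $w_i,w_j\le Cm^{-d/2}$ and $\rho\le\ell_i\le2\rho$. Since $|F|\ls b_i$ on the support of $\psi(\cdot-z_*)$, the bound follows.

In the first case, suppose that $s_i\ge\rho^2$. Then
$$\max_zq_i(z)\le C(\rho+\sqrt{s_i})^{-d},\qquad \sum_zq'_j(z)\psi(z-z_*)\ls\rho^d(\rho+\sqrt{s_j})^{-d}.$$
Also $(r+\sqrt{t_i})(\rho+\sqrt{s_i})\ge c\ell_i\sqrt m$, and likewise for $j$. This proves \eqref{fij} whenever $|F|\ls b_i+b_j$ on the support of $\psi(\cdot-z_*)$, that is, unless $F$ is a coordinate and $\ell_i,\ell_j<\rho$.

In that remaining case both sites are close to their starting points, and $w_i=\ell_i^{-d}$, $w_j=\ell_j^{-d}$. By \eqref{llt}, for $z$ of the right parity,
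$$|q_i(z)-g(z-z_*)|\ls\ell_i\,m^{-(d+1)/2},$$
and similarly for $q'_j$. Replacing both kernels by $g(z-z_*)$ changes $\phi_{ij}$ by $\ls(\ell_i+\ell_j)\rho/\sqrt m$. After this replacement, $\phi_{ij}$ is a constant times $\rho^{-d}$ times a lattice sum of a coordinate of $ye^{-|y|^2/(2\rho^2)}$. This function is odd, so comparison with the integral shows that the sum is $O(\rho^d)$. Hence $|\phi_{ij}|\ls\ell_i+\ell_j=b_i+b_j$, and \eqref{fij} is proved.

\step4{deviations} Summing over the time slices of both halves, define
$$
\sigma^{\bar p}=\sum_{\rm slices}b^{\bar p}\ell^{-d(\bar p-1)},\qquad H=\sum_{\rm slices}b^p\ell^{-\kappa_p}+r^{2-\kappa_p}\sigma^p.
$$
We have $\ell\ge r$, and only $O(y^2)$ slices have $\ell\le y$. So $\sum_{\rm slices}\ell^{-e}\le Cr^{2-e}$ for each $e>2$. Moreover, as a function of the position of $j$, the quantity $\sum_zq_i(z)q'_j(z)$ is a probability bounded by $C(1+s_j)^{-d/2}$. Since $d(\bar p-1)>2$, \eqref{fij} yields
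$$
f_i:=w_i|\phi_{i\nu'}|+\Big(\sum_jf_{ij}^{\bar p}\Big)^{1/\bar p}\ls(b_i+\sigma)\ell_i^{-d}.
$$
Consequently $|f|_2\le|f|_{\bar p}\ls\sigma$ and $|f|_p^p\ls H$. The same holds with the two halves exchanged.

We claim that, for fixed $\delta>0$ and all $y\ge n^\delta\sigma$, the right side $\Sigma$ of \eqref{exp} satisfies
\begin{equation}\label{dev}
Q(|\Sigma|>y)\ls y^{-p}H.
\end{equation}
For the two single sums this is Proposition \ref{FN}. For the double sum, introduce the vector
$$G=\sum_iu_i\xi_i\,(w_j\phi_{ij})_j\in\ell^2,$$
which depends only on the first half. By \eqref{B2}, $Q[|G|_2^p]\ls\sigma^p$ and $Q[|G|_p^p]\ls H$. Let $0<\delta'<\delta/2$. Proposition \ref{FN} gives $Q(|G|_2>n^{-\delta'}y)\ls n^{\delta'p}y^{-p}H$. On the complementary event we apply Proposition \ref{FN} to the second half, conditionally on the first. The conditional probability that the double sum exceeds $y/3$ in absolute value is then $\ls y^{-p}(|G|_p^p+r^{2-\kappa_p}|G|_2^p)$. Taking expectations and letting $\delta'\to0$ proves \eqref{dev}.

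\step5{conclusion} For $F=1$, $\sigma$ is at most a negative power of $n$, and $H\ls r^{2-\kappa_p}$. Hence
$$Q(V<c/2)\ls r^{2-\kappa_p}\le mr^{-\kappa_p}.$$

Let $F$ be a coordinate. We check that $\sigma\ls r$. If $p\le2$, then $\sigma^p\le Cmr^{p-\kappa_p}\le Cr^p$. If $p>2$, then $\sigma^2=\sum_{\rm slices}(\ell\wedge\rho)^2\ell^{-d}$. This is $O(\ln n)$ for $d\ge4$, and it is $O(\rho)=O(r^2)$ for $d=3$. It follows that $H\ls mr^{p-\kappa_p}$. Also $|Q[X_F]|\ls r$, by \eqref{fij} at time $0$. Integrating \eqref{dev}, we find
$$Q[(|X|-cR/2)_+]\ls R^{1-p}H\ls Rmr^{-\kappa_p}.$$
The proof is finished by the inequality $(|X|-RV)_+\le(|X|-cR/2)_++\frac c2R\,\one_{V<c/2}$.
\end{proof}

\section{Coupling with Brownian motion}\label{s5}

Assume $\kappa>2$ and fix $\gamma\in(\gamma_*,\frac12)$. Define
$$
\Delta_n(\mu)=\min\ \mathrm{Prob}\big(\exists t\ge0:\ |\om_t-B_t|>(t\vee n)^\gamma\big),\qquad \delta_n=n^{1-\kappa\gamma}+\one_{d=3}\,n^{\frac12-3\gamma},
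$$
where the minimum is over the couplings of $\mu$ and $\PW$. It is attained, because the event is open and the set of couplings is compact.

\begin{proposition}\label{coup}
$Q[W_\infty\Delta_n(\mu)]\ls\delta_n$.
\end{proposition}

\begin{proof}
Choose $p<p^*$ close to $p^*$, $\gamma'<\gamma$ close to $\gamma$, and $\e\in(0,\gamma')$ small. We require $\kappa_p\gamma'>1$, $\gamma'+2\e<\gamma$ and, if $d=3$, $6\gamma'>1+2\e$. Let $N$ be a power of $2$, and work under $\tQ$ with horizon $N$. All bounds are uniform in $N$.

\step1{construction} For a dyadic interval $I=[t_-,t_+]\subset[0,N]$ of length $2m\ge2$, put
$$
Y_I=\om_{t_-+m}-\tfrac12(\om_{t_-}+\om_{t_+}),\qquad T_I=\frac m{2d},\qquad n_I=t_+\vee n,\qquad r_I=n_I^{\gamma'}.
$$
If $\Lambda_I$ is the tent function of height $1$ on $I$, then
\begin{equation}\label{levy}
\om_t=\frac tN\om_N+\sum_IY_I\Lambda_I(t),\qquad 0\le t\le N.
\end{equation}
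Given $(\eta,\om)$, let $(Y_I(u))_{u\le T_I}$ be independent standard Brownian bridges from $0$ to $Y_I$. Order the intervals by decreasing length. Let $\mathcal H_{I,u}$ be generated by $\eta$, by $\om_N$, by the bridges of the earlier intervals, and by $Y_I(\cdot)$ up to time $u$. Define
$$
a_I(u)=\tQ[Y_I\,|\,\mathcal H_{I,u}]-Y_I(u),\qquad B_I(u)=Y_I(u)-\int_0^u\frac{a_I(u')}{T_I-u'}\,du'.
$$
Projecting the stochastic differential equation of the bridge shows that $B_I$ is an $(\mathcal H_{I,u})$-martingale. By L\'evy's theorem, it is a standard Brownian motion in this filtration. So the processes $B_I$ are independent of one another and of $\eta$.

\step2{the drift} Write $\rho=\sqrt{T_I-u}$. The variable $Y_I-Y_I(u)$ is $(\rho^2/T_I)Y_I$ plus a centered Gaussian of variance at most $\rho^2$ per coordinate. Since $\om$ has law $P$,
\begin{equation}\label{triv}
\|a_I(u)\|_{L^s(\tQ)}\le C_s\rho\qquad\text{for all }s\ge1.
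\end{equation}

The likelihood of $Y_I=y$, given the bridge up to time $u$, is proportional to
$$\exp\{-|y-Y_I(u)|^2/(2\rho^2)+|y|^2/(2T_I)\}.$$
By the Markov property of $\mu_N$, it follows that $a_I(u)=X/V$. Here $X$ and $V$ are defined by \eqref{M} on the interval $I$, with
$$x=\om_{t_-},\qquad x'=\om_{t_+},\qquad z_*=Y_I(u)+\tfrac12(x+x').$$
Given $(x,x',z_*)$, the environment at the times strictly between $t_-$ and $t_+$ has law $VQ/Q[V]$.

We apply Proposition \ref{mid} with $n_I$ in place of $n$. Its condition on $z_*$ fails with probability at most $n_I^{-A}$, where $A$ can be made arbitrarily large by the choice of $K$. On that event we use \eqref{triv}. We conclude that
\begin{equation}\label{abd}
\tQ\big[(|a_I(u)|-n_I^\e r)_+\big]\le n_I^{\e+o(1)}\,m\,r^{1-\kappa_p}
\end{equation}
whenever $r_I\le r\le n_I^{-\e}\rho$ and, if $d=3$, $r^2\ge\rho$.

If $d=3$ and $\rho>r_I^2$, let $a^\circ_I(u)$ be the projection of $a_I(u)$ onto the centered ball of radius $n_I^\e\sqrt\rho$. In all other cases let $a^\circ_I(u)=0$. We use \eqref{abd} with $r=\sqrt\rho$ in the first case and with $r=r_I$ otherwise. For all $\rho\ge n_I^\e r_I$ this gives
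\begin{equation}\label{abd2}
\tQ\big[(|a_I(u)-a_I^\circ(u)|-n_I^\e r_I)_+\big]\le n_I^{\e+o(1)}\,m\,r_I^{1-\kappa_p}.
\end{equation}
Now $Y_I=\widetilde B_I(T_I)+e_I$, where
$$
\widetilde B_I(u)=B_I(u)+\int_0^u\frac{a^\circ_I(u')}{T_I-u'}\,du',\qquad e_I=\int_0^{T_I}\frac{a_I(u)-a^\circ_I(u)}{T_I-u}\,du.
$$
In terms of $\rho$, the measure $du/(T_I-u)$ is $2\,d\rho/\rho$. We bound the part $\rho<n_I^\e r_I$ of the integral $e_I$ by \eqref{triv}, and the rest by \eqref{abd2}. Markov's inequality then gives
$$\tQ(|e_I|>n_I^{2\e}r_I)\le n_I^{o(1)}\,m\,r_I^{-\kappa_p}.$$
The intervals with $n_I\in[n',2n')$ have total length $O(n'\ln n')$. Summing over $n'=2^jn$, we get
\begin{equation}\label{ebd}
\tQ\big(\exists I:\ |e_I|>n_I^{\gamma'+2\e}\big)\ls n^{1-\kappa_p\gamma'}.
\end{equation}

\step3{removing the remaining drift when $d=3$} For each $I$,
$$
\int_0^{T_I}\frac{|a_I^\circ(u)|^2}{(T_I-u)^2}\,du\le2n_I^{2\e}\int_{r_I^2}^\infty\frac{d\rho}{\rho^2}=2n_I^{2\e-2\gamma'}.
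$$
The integral vanishes unless $T_I>r_I^4$, and there are $O(n'^{\,1-4\gamma'})$ such intervals with $n_I\in[n',2n')$. The sum of these integrals over $I$ is therefore at most $Cn^{1+2\e-6\gamma'}$.

Run the processes $\widetilde B_I$ one after the other, and condition on $\eta$. By Girsanov's theorem and Pinsker's inequality, their joint law is within total variation distance $Cn^{\frac12+\e-3\gamma'}$ of that of independent Brownian motions. For $d\ge4$ the two laws coincide.

\step4{conclusion} In the right side of \eqref{levy}, replace $Y_I$ by $\widetilde B_I(T_I)$, and replace $\om_N$ by an independent centered Gaussian vector with covariance $(N/d)I_d$. Add independent Brownian bridges with diffusion matrix $d^{-1}I_d$ on the unit intervals, and call the result $\widetilde B$. By L\'evy's construction, the law of $\widetilde B$ given $\eta$ is within the total variation distance of Step 3 from $\PW$ on $[0,N]$.

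Suppose that the event in \eqref{ebd} does not occur, and let $t\le\sqrt N$. There are $O(\ln(t\vee n))$ intervals containing $t$ with $t_+\le4(t\vee n)$. Every other interval containing $t$ has the form $[0,t_+]$, and then $\Lambda_I(t)\le2t/t_+$. Hence
$$\sum_I|e_I|\Lambda_I(t)\le C(t\vee n)^{\gamma'+2\e}\ln(t\vee n).$$
Outside an event of negligible probability, the linear terms and the unit bridges are at most $(t\vee n)^{\gamma'}$ for all $t\le\sqrt N$. So $|\om_t-\widetilde B_t|\le(t\vee n)^\gamma$ for all these $t$, if $n$ is large.

Let $\Delta_{n,t_0}$ be defined like $\Delta_n$, with $t$ restricted to $[0,t_0]$. We have shown that, for $N\ge t_0^2$,
$$
Q[W_N\Delta_{n,t_0}(\mu_N)]\ls n^{1-\kappa_p\gamma'}+\one_{d=3}\,n^{\frac12+\e-3\gamma'}.
$$
Let $N\to\infty$ and use Fatou's lemma. Then let $t_0\to\infty$; by compactness of the set of couplings, $\Delta_{n,t_0}(\mu)\uparrow\Delta_n(\mu)$. Finally let $p\to p^*$, $\gamma'\to\gamma$ and $\e\to0$.
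\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th1}, and of Theorem \ref{th2}(a)]
If $\kappa=2$, then $\alpha=0$ and $\gamma_*=\frac12$, and the upper bound on $\Pi_n$ is trivial. For $\gamma>\frac12$, Theorem \ref{th2}(a) follows from the identity $Q[W_n\mu_n(\cdot)]=P(\cdot)$, Hoeffding's inequality and the Borel--Cantelli lemma, together with $Q\mu\ll P$.

Let $\kappa>2$ and $\gamma\in(\gamma_*,\frac12)$. By \eqref{str},
$$
W_kD_n(\mu_k,n^\gamma)=\max_E\big\{P[\bz_k;E]-W_k\PW(E^{n^\gamma})\big\}.
$$
This is a maximum of finitely many uniformly integrable martingales, hence a submartingale in $k$. Its limit is at most $W_\infty\Delta_n(\mu)$. We apply Doob's inequality, Proposition \ref{coup} and the Borel--Cantelli lemma, and recall that $\inf_kW_k>0$. This gives, a.s.\ along the powers of $2$,
\begin{equation}\label{upper}
\sup_{k\le\infty}D_n(\mu_k,n^\gamma)\ls\delta_n.
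\end{equation}
The function $D_n(\mu_k,r)$ increases with $n$ and decreases with $r$, and the exponents in $\delta_n$ are continuous in $\gamma$. So \eqref{upper} holds along all integers. In particular $D_n(\mu_n,n^\gamma)\to0$.

If $\gamma\in(\frac12-\alpha,\frac12)$, then $\gamma>\frac3{2\kappa+2}$, and $\gamma>\frac14$ when $d=3$. Thus $\gamma>\gamma_*$, and $\delta_n$ is smaller than $n^{\gamma-1/2}$ by a power of $n$. By \eqref{str}, $\sup_k\Pi_n(\mu_k)\le n^{\gamma-1/2}$ for large $n$. This is the upper bound in Theorem \ref{th1}.

It remains to construct a single coupling for $\mu$. Almost surely $\Delta_{2^j}(\mu)\to0$. Restrict the corresponding optimal couplings to the event $\mathcal E=\{|\om_t-B_t|=O(t^\gamma)\}$, and add them with weights $2^{-j}$. The masses of the restrictions tend to $1$, so $\mu$ is absolutely continuous with respect to the first marginal of the sum. Multiplying by the density, we obtain a probability carried by $\mathcal E$, with first marginal $\mu$ and second marginal $P'\ll\PW$.

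The tail $\sigma$-field of Brownian motion is trivial, so $P'$ and $\PW$ agree on it. By the exact coupling theorem \cite[Chapter 4]{Tho}, they can be coupled so that the two paths coincide from some finite time on. Gluing the two couplings completes the proof.
\end{proof}

\section{Lower bounds}\label{s6}

In this section $n$ runs over the powers of $2$, the law $\tQ$ has horizon $n$, and $r=n^\gamma$ with $\gamma>0$. We put
$$\underline D_n=\inf_{n\le k\le\infty}D_n(\mu_k,r).$$
Suppose that $G\ge0$ depends on the path and on the environment up to time $n$. Then $(P[\bz_kG])_{k\ge n}$ is a martingale with mean $\tQ[G]$. By Doob's inequality and the Borel--Cantelli lemma,
\begin{equation}\label{doob}
\sup_{k\ge n}\mu_k[G]\ls\tQ[G]\qquad Q\text{-a.s.}
\end{equation}
We also use that, under $\tQ$, disjoint time blocks of equal length are i.i.d.\ when each is seen from the position of the path at its start.

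\begin{proposition}\label{low1}
Almost surely:

{\rm (a)} if $\gamma<1/\kappa$, then $\underline D_n\to1$;

{\rm (b)} if $\frac1\kappa<\gamma<\frac{d+2}{2(d+\kappa)}$, then $\underline D_n\ge n^{1-\kappa\gamma-o(1)}$.
\end{proposition}

\begin{proof}
\step1{peaks} Let $A=r^dn^\e$ with $\e>0$ small. We claim that there is a deterministic $\tau=n^{o(1)}$ such that
$$q:=Q(W_\tau>A)=A^{-p^*+o(1)}.$$
The upper bound is Markov's inequality. For the lower bound we concatenate high values of the partition function, an idea used in \cite{JL1,JL2}. Given $\delta>0$, Theorem B(i) provides $u>1$ and $t_0$ such that $Q(\max_{t\le t_0,x}Z_t(x)>u)\ge u^{-p^*-\delta}$. Restart the polymer at the first site where this happens, and repeat $j=\lceil\ln A/\ln u\rceil$ times. This gives $Q(\max_{t\le jt_0}W_t>A)\ge u^{-j(p^*+\delta)}$. We choose the best $\tau\le jt_0$, and let $\delta\to0$ slowly.

Call $(t,x)$ a {\it peak} if $W_\tau\circ\theta_{t,x}>A$. Given $K$ times $t_j\le n-\tau$, let $E$ be the set of paths that are at a peak at one of these times. A path in $E^r$ is within distance $r$ of a peak at one of them. Hence
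\begin{equation}\label{BE}
Q[\PW(E^r)]\le CKr^dq=CKAq\,n^{-\e}.
\end{equation}

\step2{proof of {\rm (a)}} Take $K=\lceil n^{\e/2}/(Aq)\rceil$ and $t_j=j\tau$ for $0\le j<K$. Since $Aq=n^{-\kappa\gamma-\e(p^*-1)+o(1)}$, we have $K\tau\le n$ if $\e$ is small. By independence of the blocks,
$$\tQ(E^c)=(1-Q[W_\tau;W_\tau>A])^K\le e^{-KAq}\le e^{-n^{\e/2}}.$$
By \eqref{doob}, $\inf_{k\ge n}\mu_k(E)\to1$ a.s. By \eqref{BE}, $\PW(E^r)\to0$ a.s. Now use \eqref{str}.

\step3{proof of {\rm (b)}} The range of $\gamma$ is empty unless $\kappa>2$, so we can fix $p\in(1+\frac2d,p^*\wedge2)$. Since $dp^*=d+\kappa$, we can take $\e$ so small that $qn^{1+d/2}$ is at least a positive power of $n$. Let $\ell=\lceil n^\delta\rceil$, with $\delta$ much smaller than this power. Let the $t_j$ be the multiples of $\ell$ in $[n/2,n-\ell]$. Then
$$b:=KAq=n^{1-\kappa\gamma-\delta-\e(p^*-1)+o(1)}$$
is a negative power of $n$.

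Put $g=(A/W_\tau)\one_{W_\tau>A}\in[0,1]$ and $g_j=g\circ\theta_{t_j,\om_{t_j}}$. Under $\tQ$ the $g_j$ are independent with mean $Aq$. We have
$$\one_E\ge1-\prod_j(1-g_j)\ge\sum_jg_j-\sum_{j<j'}g_jg_{j'}.$$
By \eqref{doob}, the $\mu_k$-mean of the last sum is $\ls b^2=o(b)$, uniformly in $k\ge n$. For the first sum,
$$
W_k\,\mu_k\Big[\sum_jg_j\Big]=\sum_{j,x}Z_{t_j}(x)\,(gW_{k-t_j})\circ\theta_{t_j,x}.
$$
We simplify the right side in two stages.

First we replace $W_{k-t_j}$ by $W_\ell$. By \eqref{p2p}, \eqref{B2} and Doob's inequality, $\|\sup_{t\ge t'}|W_t-W_{t'}|\,\|_p\le Ct'^{-c}$ for some $c>0$. Conditioning at time $\tau$, we get $Q[g\sup_{t\ge\ell}|W_t-W_\ell|]\le CAq\,\ell^{-c}$. So the supremum over $k$ of the error has mean at most $Cb\,\ell^{-c}$.

Next we replace $gW_\ell$ by its mean $Aq$. Split the points $x$ into their classes modulo $2\ell+1$. Within one class, the variables $(gW_\ell)\circ\theta_{t_j,x}$ are i.i.d., the coefficients $Z_{t_j}(x)$ are predictable, and $Q[(gW_\ell)^p]\le CA^pq$. By \eqref{B2} and \eqref{p2p}, the error has $L^p$ norm at most
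$$
C\ell^d\big(A^pqKn^{-\kappa_p/2}\big)^{1/p}=C\ell^d\,b\,(Kqn^{d/2})^{-(p-1)/p}.
$$

Both errors are smaller than $b$ by a power of $n$, so they are a.s.\ $o(b)$. What remains is $Aq\sum_jW_{t_j}=b(W_\infty+o(1))$. Thus $\inf_{k\ge n}\mu_k(E)\ge b(1-o(1))$, while $\PW(E^r)=o(b)$ a.s.\ by \eqref{BE}. Hence $\underline D_n\ge b/2$ for large $n$. Finally let $\e,\delta\to0$.
\end{proof}

We turn to the obstruction that is specific to three dimensions.

\begin{proposition}\label{low2}
Let $d=3$. Almost surely:

{\rm (a)} if $\gamma<\frac16$, then $\underline D_n\to1$;

{\rm (b)} if $p^*>2$ and $\gamma<\frac14$, then $\underline D_n\ge n^{-1/4}$ for large $n$.
\end{proposition}

\begin{proof}
\step1{a test function} Let $L=\lfloor n^a\rfloor$, with $a\in(2\gamma,\frac13)$ in case (a) and $a\in(2\gamma,\frac12)$ in case (b). Then $r/L$ is smaller than $L^{-1/2}$ by a power of $n$. Let $t_1,\dots,t_K$ be the multiples of $L^2$ in $[n/2,n-L^2]$, so that $K$ is of order $n/L^2$.

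Fix a smooth, compactly supported, non-zero function $\varphi$ on $\R^3$ that is odd in $x_1$ and non-negative for $x_1>0$. For $x\in\R^3$ and a continuous path $\om$, define
$$
a_j(x)=L^{-5/2}\sum_{t_j<t\le t_j+L^2}\ \sum_y\xi_{(t,y)}\,\varphi\Big(\frac{y-x}L\Big),\qquad \varphi_j(\om)=\varphi\Big(\frac{\om_{t_j+L^2}-\om_{t_j}}L\Big),
$$
$$
G(\om)=\frac1K\sum_ja_j(\om_{t_j})\,\varphi_j(\om).
$$
We multiply each $a_j$ by a smooth cutoff at scale $n$, equal to $1$ for $|x|\le n$ and to $0$ for $|x|\ge2n$. This has no effect on nearest neighbor paths.

By \eqref{B2}, the function $a_j(L\,\cdot)$ and its derivatives have bounded moments of all orders at each point. Sobolev's inequality on unit cubes and the Borel--Cantelli lemma give $\sup_{j,x}(|a_j|+L|\nabla a_j|)\ls1$ a.s. Since $\varphi$ is odd, the terms of $G$ are martingale differences under $\PW$. Therefore, a.s.,
\begin{equation}\label{G}
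\sup|G|\ls1,\qquad \mathrm{Lip}(G)\ls L^{-1},\qquad \PW[G]=0,\qquad \PW[G^2]\ls K^{-1}.
\end{equation}

Under $\tQ$, given the path, $\xi_{(t,y)}$ has mean $\chi\one_{y=\om_t}$. So the terms of $G$ are i.i.d.\ with bounded variance and with mean
$$
\bar g=\chi L^{-5/2}\sum_{t=1}^{L^2}P\big[\varphi(\om_t/L)\varphi(\om_{L^2}/L)\big]\sim\chi L^{-1/2}\int_0^1\PW[\varphi(B_s)\varphi(B_1)]\,ds.
$$
The integral is positive, because the heat flow preserves oddness and positivity on $\{x_1>0\}$.

\step2{proof of {\rm (a)}} Here $L/K$ is a negative power of $n$. Let $E=\{G\ge\bar g/2\}$. Chebyshev's inequality and \eqref{doob} give $\sup_{k\ge n}\mu_k(E^c)\ls L/K$. By \eqref{G}, $G\ge\bar g/4$ on $E^r$ for large $n$, and so $\PW(E^r)\ls L/K$. Now use \eqref{str}.

\step3{proof of {\rm (b)}} We show that, for some $c>0$ and all finite $k\ge n$,
\begin{equation}\label{second}
Q\Big[\big(P[\bz_k(G-\bar g)]\big)^2\Big]\le Cn^{-c}L^{-1}.
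\end{equation}
For two paths $\om,\om'$, let $N_k$ be the number of times in $[1,k]$ at which they meet. Let $Q'$ be the probability $(1+\chi)^{-N_k}\bz_k(\om)\bz_k(\om')Q$. The left side of \eqref{second} equals
$$
P^{\otimes2}\Big[(1+\chi)^{N_k}\Big\{\big(Q'[G(\om)]-\bar g\big)\big(Q'[G(\om')]-\bar g\big)+\mathrm{Cov}_{Q'}\big(G(\om),G(\om')\big)\Big\}\Big].
$$
Under $Q'$ the $\xi_i$ are independent, with bounded means and variances. Their law is unchanged off the two paths, and their mean is $\chi$ at the sites visited by exactly one path. The variable $N_\infty$ is geometric and $W_n$ is bounded in $L^2$. So $(1+\chi)^{N_\infty}$ has a finite moment of some order larger than $1$.

The quantity $Q'[G(\om)]-\bar g$ is an average of $K$ centered i.i.d.\ functions of $\om$, each $O(L^{-1/2})$, plus an error. The error is at most $CL^{-1/2}K^{-1}\sum_jU_j$, where $U_j$ is the fraction of times $t$ in the $j$-th block with $|\om'_t-\om_{t_j}|\le CL$. Since $t\ge n/2$, we have $P^{\otimes2}[U_j]\le C(L/\sqrt n)^3$. Hence, for $s\ge2$,
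$$
\big\|Q'[G(\om)]-\bar g\big\|_{L^s(P^{\otimes2})}\le C_sL^{-1/2}\big(K^{-1/2}+(L/\sqrt n)^{3/s}\big).
$$
By H\"older's inequality, the product term satisfies the bound in \eqref{second}.

The covariance equals $K^{-2}\sum_j\varphi_j(\om)\varphi_j(\om')(c_j+O(L^{-3}))$, where $c_j$ is a bounded function of $(\om_{t_j},\om'_{t_j})$. If $N_k$ is replaced by $N_{t_j}$, the term containing $c_j$ has mean zero, because $\varphi$ is odd. By \eqref{p2p}, this replacement costs at most
$$C\big(Q[W_\infty^2]-Q[W_{t_j}^2]\big)\le Cn^{-1/2}.$$
The covariance therefore contributes $O(K^{-1}L^{-1})$, and \eqref{second} follows.

The process $P[\bz_k(G-\bar g)]$ is a martingale for $k\ge n$. By Doob's inequality and the Borel--Cantelli lemma, a.s.\ $\inf_{k\ge n}\mu_k[G]\ge\bar g/2$ for large $n$. On the other hand, \eqref{G} gives
$$\mu_k[G]=\mu_k[G]-\PW[G]\ls r/L+D_n(\mu_k,r).$$
Hence $\underline D_n\ge n^{-a/2-o(1)}$, and $a<\frac12$.
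\end{proof}

\begin{proof}[End of the proof of Theorems \ref{th1} and \ref{th2}]
For $n\le n'\le2n$ and $k\in\{n',\infty\}$ we have $D_{n'}(\mu_k,r)\ge\underline D_n$. After an arbitrarily small change of $\gamma$, the two propositions therefore apply along all integers, both to $\mu_n$ and to $\mu$.

Parts (a) give $D_n(\mu_n,n^\gamma)\to1$ and $D_n(\mu,n^\gamma)\to1$ for $\gamma<\gamma_*$. Take $0<\gamma<\gamma'<\gamma_*$. Under any coupling, the event $\{\sup_t(1+t)^{-\gamma}|\om_t-B_t|\le C\}$ has probability at most $1-D_n(\mu,n^{\gamma'})$ for large $n$. So it is a null event, and Theorem \ref{th2}(b) is proved.

For Theorem \ref{th1}, note that $D_n(\mu_k,n^\gamma)>n^{\gamma-1/2}$ implies $\Pi_n(\mu_k)\ge n^{\gamma-1/2}$, by \eqref{str}. It suffices to verify this inequality for $\gamma$ slightly smaller than $\frac12-\alpha$. There are three cases.
\begin{itemize}
\item If $\kappa=2$, it follows from Proposition \ref{low1}(a).
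\item If $\kappa>2$ and $\alpha=\frac{\kappa-2}{2\kappa+2}$, then $\frac12-\alpha=\frac3{2\kappa+2}$ lies strictly between $\frac1\kappa$ and $\frac{d+2}{2(d+\kappa)}$. For $\gamma<\frac3{2\kappa+2}$ we have $1-\kappa\gamma>\gamma-\frac12$, so Proposition \ref{low1}(b) applies.
\item Otherwise $d=3$, $\kappa>5$ and $\alpha=\frac14$. Then $p^*>2$, and Proposition \ref{low2}(b) applies.
\end{itemize}
This completes the proof.
\end{proof}

\end{document}
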